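\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\begin{document}

\title[Infinite cascades and complete ionization]{A multi-level energy method for infinite cascade systems and complete ionization by localized periodic fields of arbitrary strength}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\footnotesize
{\bf Abstract.}
We study a quantum particle bound by a potential, for instance the Coulomb potential, and driven by a compactly supported field which is a trigonometric polynomial in time. Under a nondegeneracy condition on the highest harmonic, we prove that there is no Floquet bound state and that every state leaves every bounded region. This holds in all dimensions, for all nonzero amplitudes and all frequencies, and without any symmetry. Costin, Lebowitz and Tanveer had obtained the conclusion for a monochromatic radial field which is bounded away from zero on a ball. Our fields may be merely measurable when they are bounded away from zero on their support. When they are regular, they may vanish to any order at the edge of the support and may change sign. In particular, the hydrogen atom is completely ionized by every linearly polarized monochromatic dipole field cut off at a finite distance. The proof treats the Fourier components of a bound state as an infinite cascade system, half of whose components are observed outside the coupling region. The other components are recovered by a duality identity and a hierarchy of weighted energies.
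\end{quote}

\section{Introduction}

An oscillating field can free a quantum particle from a potential well. For weak fields the process is described by Fermi's golden rule. For strong fields perturbation theory does not apply, and the ionization rate need not increase with the amplitude. One may then ask whether part of the wave function stays bound forever for some amplitude and some frequency. We answer this question for a large class of localized fields, by turning it into a problem of indirect observation.

\smallskip
\noindent{\bf Complete ionization.}
Consider in $L^2(\R^d)$ the equation
\begin{equation}\label{schr}
i\psi_t=\big(-\Delta+V(x)+W(t,x)\big)\psi,\qquad
W(t,x)=\sum_{0<|j|\le J}c_j(x)e^{-ij\omega t},
\end{equation}
where $\omega>0$, $V$ and $W$ are real, and the $c_j$ vanish outside a compact set $K$. \emph{Complete ionization} means that every solution satisfies
\begin{equation}\label{ion}
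\lim_{t\to+\infty}\int_{|x|<L}|\psi(t,x)|^2\,dx=0\qquad\text{for all }L>0 .
\end{equation}
The obstruction is a \emph{Floquet bound state}. This is a nonzero solution such that $e^{i\lambda t}\psi(t)$ is $2\pi/\omega$-periodic for some $\lambda\in\R$. Such a $\lambda$ is an eigenvalue embedded in a continuous spectrum which fills the real line. One expects these eigenvalues to be absent for most parameters. The problem is to exclude them for a given field.

\smallskip
\noindent{\bf An infinite cascade system.}
Put $A=-\Delta+V$ and expand a Floquet bound state as $\psi=\sum_nu_ne^{-i(\lambda+n\omega)t}$. Then
\begin{equation}\label{ladder}
(A-\lambda-n\omega)u_n+\sum_{0<|j|\le J}c_ju_{n-j}=0,\qquad n\in\Z .
\end{equation}
After a shift of the index we may assume $-\omega<\lambda\le0$. Outside $K$ the equations decouple. The components with $n\ge1$ have positive energy, and so they vanish near infinity. Nothing of the kind is known for $n\le0$. Thus only some of the components are observed, and the observation region does not meet the coupling region.

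\smallskip
\noindent{\bf The multi-level energy method.}
Alabau-Boussouira \cite{AB03,AB13} treated this configuration for finite systems of wave equations. In \cite{AB13}, each of two consecutive equations is tested against the unknown of the other. The self-adjoint operator cancels, and a partially coercive coupling then controls the unobserved component. The estimates close because each component is measured at its own level, in a hierarchy of energies.

We borrow this duality identity, the use of partial coercivity, and the principle of one weight for each level. No theorem of \cite{AB13} is used, since our cascade has no last equation from which to start an induction. We give level $n$ the weight $z^n$, where $z$ is a large complex parameter, and study $\Psi(z)=\sum_nu_nz^n$. The observation limits the growth of $\Psi$ to $\exp(M|z|^{2J/3})$. If the coupling is coercive on $K$, the duality identity shows that such slow growth forces $\Psi$ to be bounded. The cascade then terminates, and we can descend it one level at a time. Couplings which degenerate or change sign require several rounds of this argument.

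The results are Theorems \ref{nobound} and \ref{ionization}. They apply for example to
\begin{equation}\label{hydrogen}
i\psi_t=\Big(-\Delta-\frac{Z}{|x|}+\chi(x)\,(\mathcal E\cdot x)\cos\omega t\Big)\psi\qquad\text{in }\R^3,
\end{equation}
for all $Z\in\R$, $\mathcal E\ne0$ and $\omega>0$. Here $\chi$ is a sharp or smooth cutoff to an arbitrarily large ball. The case $\chi\equiv1$ is not covered.

\smallskip
\noindent{\bf On the literature on ionization by fields of arbitrary strength.}
The link between \eqref{ion} and the Floquet spectrum goes back to Howland \cite{How}, Yajima \cite{Y77}, and Enss and Veseli\'c \cite{EV}. Weak fields are studied in \cite{Y82,SW}. For arbitrary amplitudes, most results concern point interactions: see \cite{CCLR} for $d=1$, \cite{BCT} for $d=2$ and \cite{CDFM} for $d=3$. Costin, Lebowitz and Stucchio \cite{CLS} treat a one-dimensional $\delta$-well in a dipole field, and they already use continuation to complex times. Ionization can fail. It does so for exceptional parameters of oscillating $\delta$-potentials \cite{RCL}, and for certain potentials built from solitons \cite{MSW}.

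Two works on ordinary potentials are the closest to ours. Costin, Costin and Lebowitz \cite{CCL} reduce the question to an overdetermined system of the form \eqref{ladder}, and our starting point is theirs. They settle the monochromatic case in which $V$ and $c_1$ are multiples of the characteristic function of the same set. Costin, Lebowitz and Tanveer \cite{CLT} prove complete ionization for the Coulomb potential in $\R^3$ with $W=2\Omega(|x|)\sin(\omega t-\theta)$, where $\Omega$ is smooth and nonzero on its support. Their proof separates variables and develops a WKB theory for infinite systems of ordinary differential equations. It also gives a rate of decay, which ours does not.

To our knowledge the problem has remained open for general nonradial potentials and profiles, for smooth compactly supported profiles, and for profiles which change sign, as in \eqref{hydrogen}. We treat these three cases, with any finite number of harmonics.

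\smallskip
Section \ref{sabs} contains the abstract method. The results on \eqref{schr} are stated in Section \ref{smain} and proved in Section \ref{sproofs}. Section \ref{sdisc} discusses their limits. The appendix deduces \eqref{ion} from the absence of bound states.

\section{Observation of infinite cascade systems through half of their components}\label{sabs}

Let $X$ be a complex Hilbert space, with scalar product linear in the first variable. Fix $\lambda\in\R$, $\omega>0$ and an integer $J\ge1$. Sums over $j$ run over $0<|j|\le J$. The letters $M$ and $\kappa$ denote positive constants which may change from line to line. We consider the system
\begin{equation}\label{abs}
(A-\lambda-n\omega)u_n+\sum_jC_ju_{n-j}=0,\qquad n\in\Z,
\end{equation}
under the hypothesis
$$
(A1)\qquad A\text{ is self-adjoint in }X,\text{ and the operators }C_j\text{ are bounded.}
$$

\begin{Definition}
A \emph{solution} of \eqref{abs} is a sequence in $D(A)$, bounded in $X$, which satisfies all the equations. It has \emph{order at most} $\rho$ if, for some $M$,
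$$
\sum_{n\ge1}\|u_n\|R^n\le Me^{MR^\rho}\qquad\text{for all }R>0 .
$$
\end{Definition}

\subsection{Main result for abstract cascade systems}
We assume that the outermost coupling is partially coercive, and that a bounded observation operator $B$ sees what the coupling misses:
\begin{align*}
(A2)&\qquad \exists\,\Pi\in\mathcal L(X),\ \alpha>0:\quad \re\langle C_Jv,v\rangle\ge\alpha\|\Pi v\|^2\quad\forall v\in X,\\
(A3)&\qquad \exists\,\beta>0:\quad \|v\|^2\le\beta\big(\|\Pi v\|^2+\|Bv\|^2\big)\quad\forall v\in X .
\end{align*}

\begin{Theorem}\label{absthm}
Assume $(A1)$--$(A3)$. Let $(u_n)$ be a solution of \eqref{abs} of order at most $\rho<J$. If $Bu_n=0$ for all $n\ge1$, then $u_n=0$ for all $n\ge1$.
\end{Theorem}

\begin{Remark}
The condition $\rho<J$ is sharp. Take $X=\mathbb C$, $A=\lambda=0$, $B=0$, $C_{\pm J}=\Pi=1$, and let the other couplings be zero. The Laurent coefficients of $\exp\big((z^J-z^{-J})/(J\omega)\big)$ form a solution of order $J$.
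\end{Remark}

\subsection{Proof of the main result for abstract cascade systems}
The three lemmas below will also be used when $(A2)$ fails. We set
$$
\Psi^+(z)=\sum_{n\ge1}u_nz^n,\qquad \Psi^-(z)=\sum_{n\le0}u_nz^n,\qquad \Psi=\Psi^++\Psi^-,
$$
$$
C(z)=\sum_jC_jz^j,\qquad P(z)=A-\lambda+C(z).
$$

\begin{Lemma}[Weighted states and duality]\label{dual}
Assume $(A1)$, and let $(u_n)$ be a solution of finite order. Then $\Psi^+$ is entire and $\Psi^-$ is holomorphic for $|z|>1$, both with values in $D(A)$. The function $\Psi^-$ is bounded for $|z|\ge2$. For $|z|>1$,
\begin{gather}
P(z)\Psi=\omega z\,\partial_z\Psi,\label{eqPsi}\\
P(z)\Psi^+=\omega z\,\partial_z\Psi^++f(z),\qquad \|f(z)\|\le M|z|^J,\label{eqplus}\\
\im\langle C(z)\Psi,\Psi\rangle=\omega\im\langle z\,\partial_z\Psi,\Psi\rangle,\label{duality}
\end{gather}
where $f(z)$ lies in the sum of the ranges of the $C_j$.
\end{Lemma}

\begin{proof}
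By \eqref{abs}, $\|Au_n\|\le M(1+|n|)\max_{|j|\le J}\|u_{n-j}\|$. This gives the convergence of the series in $D(A)$ and the bound on $\Psi^-$. Multiplying \eqref{abs} by $z^n$ and summing over $\Z$ gives \eqref{eqPsi}. Summing over $n\ge1$ gives \eqref{eqplus}, with
$$
f(z)=\sum_{j<0}\ \sum_{m=1}^{-j}C_ju_mz^{m+j}-\sum_{j>0}\ \sum_{m=1-j}^{0}C_ju_mz^{m+j}.
$$
Finally, test equation $n$ against $u_m$ and equation $m$ against $u_n$. Since $A$ is symmetric,
$$
\sum_j\big(\langle C_ju_{n-j},u_m\rangle-\langle u_n,C_ju_{m-j}\rangle\big)=\omega(n-m)\langle u_n,u_m\rangle .
$$
Multiplying by $z^n\bar z^m$ and summing over $n$ and $m$ gives \eqref{duality}.
\end{proof}

The next lemma absorbs the derivative on the right of these identities.

\begin{Lemma}[Absorption]\label{absorb}
Let $F$ be an $X$-valued function, holomorphic near the disc $|z-z_0|\le r$. Assume that $\|F\|\le\ell\|F'\|+b$ on this disc, with constants $\ell>0$ and $b\ge0$. Then
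$$
\|F(z_0)\|\le2b+e^{1-r/(e\ell)}\max_{|z-z_0|\le r}\|F(z)\| .
$$
\end{Lemma}

\begin{proof}
Let $m(s)$ be the maximum of $\|F\|$ on $|z-z_0|\le s$. Cauchy's inequality gives $m(s)\le e^{-1}m(s+e\ell)+b$ whenever $s+e\ell\le r$. Iterate this $\lfloor r/(e\ell)\rfloor$ times, starting from $s=0$.
\end{proof}

We shall always use the lemma in the following situation:
\begin{equation}\label{gain}
|z_0|=R,\quad r=\delta R,\quad \ell=MR^{1-\gamma},\quad \max\|F\|\le Me^{MR^\rho},\quad \rho<\gamma,
\end{equation}
with $\delta$ and $M$ independent of $R$. It then gives $\|F(z_0)\|\le2b+1$ for large $R$. We call $\gamma$ the \emph{gain}.

The set $\mathcal R=\{z: z^J\in i\R\}$ consists of $2J$ rays. For $0<\eta\le1/3$ we set
$$
\Sigma_\eta^\pm=\big\{z:\ |z|\ge1/\eta,\ \big|z^J\mp i|z|^J\big|\le\eta|z|^J\big\},\qquad \Sigma_\eta=\Sigma_\eta^+\cup\Sigma_\eta^- .
$$
Given $\eta$, if $\delta$ is small enough, then $\Sigma_\eta$ contains the disc $|z-z_0|\le\delta|z_0|$ for all large $z_0\in\mathcal R$.

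\begin{Lemma}\label{PL}
Let $F$ be an entire $X$-valued function with $\|F(z)\|\le Me^{M|z|^\rho}$, where $\rho<J$. Let $\eps\ge0$. If $\|F(z)\|\le Me^{\eps|z|^{J/2}}$ on $\mathcal R$, then $\|F(z)\|\le Me^{\sqrt2\,\eps|z|^{J/2}}$ on $\mathbb C$. If $\eps=0$, then $F$ is constant.
\end{Lemma}

\begin{proof}
The rays cut the plane into sectors of opening $\pi/J$. In the sector with bisector $\arg z=\theta$, the function $F(z)\exp(-\sqrt2\,\eps(ze^{-i\theta})^{J/2})$ has order less than $J$ and is bounded on the boundary. It is bounded in the sector by the Phragm\'en--Lindel\"of theorem. The last assertion is Liouville's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{absthm}]
For $z\in\Sigma^\pm_\eta$ we have $\|C(z)\mp i|z|^JC_J\|\le M\eta|z|^J$. Hence $(A2)$ gives
$$
\alpha\|\Pi v\|^2\le|z|^{-J}\,|\im\langle C(z)v,v\rangle|+M\eta\|v\|^2 .
$$
Insert this in $(A3)$ and fix $\eta$ so small that the last term is absorbed. Take $v=\Psi(z)$. Since $B\Psi=B\Psi^-$ is bounded, \eqref{duality} gives $\|\Psi\|^2\le M|z|^{1-J}\|\partial_z\Psi\|\|\Psi\|+M$. Therefore
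$$
\|\Psi\|\le M|z|^{1-J}\|\partial_z\Psi\|+M\qquad\text{on }\Sigma_\eta .
$$
Lemma \ref{absorb}, with gain $J>\rho$, shows that $\Psi$ is bounded at infinity along $\mathcal R$. So $\Psi^+$ is bounded on $\mathcal R$. By Lemma \ref{PL} it is constant, and $\Psi^+(0)=0$.
\end{proof}

\section{Main applicative results}\label{smain}

\subsection{Hypotheses and geometric preliminaries}
From now on $X=L^2(\R^d)$ with $d\ge1$. The binding potential is real and satisfies
$$
(H1)\ \begin{cases}
V=V_c+V_\infty,\text{ where }V_c\text{ is measurable with compact support},\\
|V_c|\le M\text{ if }d\le2,\qquad |V_c(x)|\le M/|x|\text{ if }d\ge3,\\
V_\infty\in C^\infty,\quad |\partial^\nu V_\infty|\le M_\nu\langle x\rangle^{-\mu-|\nu|}\text{ for some }\mu>0\text{ and all }\nu .
\end{cases}
$$
By Hardy's inequality,
\begin{equation}\label{hardy}
\|Vw\|\le M\|w\|_{H^1}\qquad\forall w\in H^1(\R^d).
\end{equation}
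Thus $A=-\Delta+V$ is self-adjoint on $H^2(\R^d)$ and bounded below. The field satisfies
$$
(H2)\ \begin{cases}
c_{-j}=\overline{c_j}\in L^\infty(\R^d),\text{ and }c_j=0\text{ outside a compact set }K,\\
\text{the interior }D\text{ of }K\text{ is not empty},\\
\R^d\setminus K\text{ has no bounded connected component.}
\end{cases}
$$
Duhamel's formula defines a unitary propagator $U(t,s)$ for \eqref{schr}. By solutions we mean the functions $U(t,0)\psi_0$ with $\psi_0\in L^2(\R^d)$.

\begin{Definition}
The set $K$ has the \emph{exterior ball property} if for each $x_*\in\partial K$ there is $x_0\notin K$ with $|x_*-x_0|=\operatorname{dist}(x_0,K)$.
\end{Definition}

Convex sets and sets with $C^2$ boundary have this property. We shall assume one of two nondegeneracy conditions on the highest harmonic. The first requires no regularity:
$$
(H3)\qquad \re c_J\ge\alpha\quad\text{a.e. on }K,\text{ for some }\alpha>0 .
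$$
The second requires neither a sign nor a lower bound near $\partial K$:
$$
(H4)\ \begin{cases}
K\text{ has the exterior ball property, and each }c_j|_K\text{ is Lipschitz},\\
c_J\text{ is real and of class }C^1\text{ in }D,\text{ and }|c_J|+|\nabla c_J|>0\text{ in }D,\\
\text{on each compact }K'\subset D,\ \ |c_j|\le M_{K'}|c_J|\text{ for all }j .
\end{cases}
$$
The last line of $(H4)$ is automatic if $J=1$, if $W=c(x)F(t)$, or if $c_J$ has no zero in $D$. A translation in time multiplies $c_J$ by an arbitrary constant of modulus one. It is therefore enough that $(H3)$ or $(H4)$ hold after such a multiplication.

\subsection{Absence of Floquet bound states and complete ionization}

\begin{Theorem}[Absence of bound states]\label{nobound}
Assume $(H1)$, $(H2)$, and either $(H3)$ or $(H4)$. Let $\omega>0$ and $\lambda\in\R$. Then the only sequence $(u_n)$ in $H^2(\R^d)$ which satisfies \eqref{ladder} and $\sum\|u_n\|^2<\infty$ is zero. Hence \eqref{schr} has no Floquet bound state.
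\end{Theorem}

\begin{Theorem}[Complete ionization]\label{ionization}
Under the same hypotheses, every solution of \eqref{schr} satisfies \eqref{ion}.
\end{Theorem}

The hypotheses do not involve $\omega$, and they are preserved when $W$ is multiplied by a positive constant. So there are no exceptional amplitudes or frequencies.

\begin{Corollary}\label{dipole}
Assume $(H1)$. Let $F$ be a nonzero real $2\pi/\omega$-periodic trigonometric polynomial with mean zero. Let $D$ be a nonempty bounded convex open set. Let $\chi$ be either the characteristic function of $\overline D$, or a $C^1$ function on $\R^d$ which is positive in $D$ and zero elsewhere. Then complete ionization holds for $W=\chi(x)F(t)$, and for $W=\chi(x)(\mathcal E\cdot x)F(t)$ with any $\mathcal E\in\R^d\setminus\{0\}$. In particular it holds for \eqref{hydrogen}.
\end{Corollary}

\begin{Remark}
The proof of Theorem \ref{nobound} uses $(H1)$ only through \eqref{hardy} and the behavior of $V$ at infinity. That theorem therefore also holds for finitely many Coulomb centers in $\R^3$.
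\end{Remark}

The restriction to finitely many harmonics cannot be replaced by analyticity in time, even for weak fields.

\begin{Proposition}[Failure for infinitely many harmonics]\label{counter}
Let $V\in C_c^\infty(\R^d)$ be real and radial, and assume that $A$ has a negative eigenvalue. For every $\omega>0$ there is a smooth real $2\pi/\omega$-periodic potential $W(t,x)$ such that $i\psi_t=(A+W)\psi$ has a Floquet bound state. It can be chosen analytic and nonconstant in $t$, supported in $|x|\le2$, and arbitrarily small in $L^\infty$.
\end{Proposition}

\section{Proofs of the main applicative results}\label{sproofs}

\subsection{Estimates for a single equation}
We need two Carleman estimates of classical type. They produce the exponents $2/3$ and $1/2$, which are familiar from quantitative unique continuation for bounded and for differentiable potentials \cite{Mes,Bak}. We prove them because we need uniformity in the energy in the first, and complex potentials in the second.

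\begin{Lemma}\label{carl}
Let $K_1$ be compact and $x_0\notin K_1$. There is a constant $M$ such that the following holds for all $u\in H^2(\R^d)$ supported in $K_1$.

{\rm(i)} If $\phi=|x-x_0|^2/2$, $E\in\R$ and $\tau\ge M$, then
$$
\tau^{3/2}\|e^{\tau\phi}u\|\le M\|e^{\tau\phi}(A-E)u\| .
$$

{\rm(ii)} If $\phi=|x-x_0|^{-2}$, $q\in W^{1,\infty}(\R^d;\mathbb C)$, $\tau>0$ and $\tau^2\ge M(1+\|q\|_{W^{1,\infty}})$, then
$$
\tau^{3/2}\|e^{\tau\phi}u\|\le M\|e^{\tau\phi}(A+q)u\| .
$$
\end{Lemma}

\begin{proof}
Put $w=e^{\tau\phi}u$ and $q=q_1+iq_2$, with $q=-E$ in case (i). Then $e^{\tau\phi}(-\Delta+q)u=Sw+Tw$, where
$$
S=-\Delta-\tau^2|\nabla\phi|^2+q_1,\qquad T=\tau(2\nabla\phi\cdot\nabla+\Delta\phi)+iq_2 .
$$
Integration by parts, justified by mollifying $w$, gives
\begin{align}\label{comm}
2\re\langle Sw,Tw\rangle={}&4\tau\int\phi''(\nabla w,\nabla\bar w)+4\tau^3\int\phi''(\nabla\phi,\nabla\phi)|w|^2\\
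&-\tau\int(\Delta^2\phi+2\nabla\phi\cdot\nabla q_1)|w|^2+2\im\int\bar w\,\nabla q_2\cdot\nabla w .\notag
\end{align}
We claim that in both cases
\begin{equation}\label{carl0}
\|Sw+Tw\|^2\ge\kappa\big(\tau\|\nabla w\|^2+\tau^3\|w\|^2\big).
\end{equation}
In case (i), $\phi''$ is the identity, $|\nabla\phi|$ is bounded below on $K_1$, and the second line of \eqref{comm} vanishes. This gives \eqref{carl0}.

In case (ii), put $a=2|x-x_0|^{-4}$. Then $\phi''\ge-a$ and $\phi''(\nabla\phi,\nabla\phi)=3a|\nabla\phi|^2$. Moreover
\begin{align*}
\|Sw\|^2+16\tau^2\|aw\|^2&\ge8\tau\re\langle Sw,aw\rangle\\
&=8\tau\int a|\nabla w|^2+8\tau\int\big(aq_1-\tfrac12\Delta a-\tau^2a|\nabla\phi|^2\big)|w|^2 .
\end{align*}
Add this to \eqref{comm}. With $L=1+\|q\|_{W^{1,\infty}}$ we obtain
\begin{align*}
\|Sw+Tw\|^2\ge{}&4\tau\int a|\nabla w|^2+4\tau^3\int a|\nabla\phi|^2|w|^2\\
&-M(\tau^2+\tau L)\|w\|^2-ML\|w\|\|\nabla w\| .
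\end{align*}
This gives \eqref{carl0} when $\tau^2/L$ is large. In both cases, \eqref{hardy} shows that $\|Vw\|^2$ is absorbed by the right side of \eqref{carl0} for large $\tau$.
\end{proof}

Estimate (ii) implies the usual \emph{unique continuation property}: if $u\in H^2$ solves $(A-E)u=0$ in a connected open set $\mathcal O$ and vanishes in a ball contained in $\mathcal O$, then $u=0$ in $\mathcal O$. Indeed, suppose that $u=0$ near $x_0$ and that $\overline B(x_0,r)\subset\mathcal O$. Apply (ii) with $q=-E$ to $\chi u$, where $\chi\in C_c^\infty(\mathcal O)$ equals $1$ near $\overline B(x_0,r)$. Letting $\tau\to\infty$ gives $u=0$ in $B(x_0,r)$, and connectedness finishes the argument.

We also use the theorem of Kato, Agmon and Simon \cite{Kato,Ag,Sim}, in the following form. \emph{Let $V$ be real and smooth for $|x|>R_0$, and let $V$ and $x\cdot\nabla V$ tend to $0$ at infinity. If $E>0$, then every square integrable solution of $-\Delta u+Vu=Eu$ in $\{|x|>R_0\}$ vanishes for large $|x|$.}

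\subsection{Proofs for measurable couplings}
In this subsection and the next, $(u_n)$ is a sequence as in Theorem \ref{nobound}. We shift the index so that $-\omega<\lambda\le0$. We use the notation of Section \ref{sabs}, with $C_j$ the multiplication by $c_j$.

\begin{Proposition}\label{order}
Assume $(H1)$ and $(H2)$. Then $u_n$ is supported in $K$ for all $n\ge1$, and $(u_n)$ has order at most $2J/3$.
\end{Proposition}

\begin{proof}
Let $n\ge1$. Outside $K$ we have $Au_n=(\lambda+n\omega)u_n$, and $\lambda+n\omega>0$. So $u_n$ vanishes for large $|x|$. All components of $\R^d\setminus K$ are unbounded, so unique continuation gives $u_n=0$ outside $K$.

Take $\phi$ as in Lemma \ref{carl}(i) with $K_1=K$, and set $b_n=\|e^{\tau\phi}u_n\|_{L^2(K)}$ for $n\in\Z$. Then $\sup_nb_n\le Me^{M\tau}$. For large $\tau$, the lemma and \eqref{ladder} give
$$
b_n\le M_0\tau^{-3/2}\max_{|j|\le J}b_{n-j},\qquad n\ge1,
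$$
where $M_0$ depends neither on $n$ nor on $\tau$. Starting from the index $n\ge1$, this inequality can be iterated $\lceil n/J\rceil$ times. For large $R$ choose $\tau^{3/2}=M_0(2R)^J$. We obtain
$$
\|u_n\|\le b_n\le Me^{MR^{2J/3}}(2R)^{-n},\qquad n\ge1 .
$$
Multiply by $R^n$ and sum.
\end{proof}

\begin{Lemma}[Descent along the cascade]\label{descent}
Let $G$ be a measurable set with nonempty interior. Assume that $c_J\ne0$ a.e. on $G$ and that all the $c_j$ vanish a.e. outside $G$. If $u_n=0$ a.e. on $G$ for all $n\ge1$, then $u_n=0$ in $\R^d$ for all $n\in\Z$.
\end{Lemma}

\begin{proof}
Suppose that $u_m=0$ a.e. on $G$ for all $m>k$. The first and second derivatives of an $H^2$ function vanish a.e. on its zero set. So $Au_{k+J}=0$ a.e. on $G$. On $G$, equation \eqref{ladder} with $n=k+J$ then reduces to $c_Ju_k=0$. By induction, all the components vanish a.e. on $G$. All the coupling terms in \eqref{ladder} are therefore zero. Each $u_n$ solves $(A-\lambda-n\omega)u_n=0$ in $\R^d$ and vanishes in a ball, so it is zero.
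\end{proof}

\begin{proof}[Proof of Theorem \ref{nobound} under $(H3)$]
Hypotheses $(A1)$--$(A3)$ hold with $\Pi=1_K$ and $B=1_{\R^d\setminus K}$. Proposition \ref{order} and Theorem \ref{absthm} give $u_n=0$ for $n\ge1$. Apply Lemma \ref{descent} with $G=K$.
\end{proof}

\subsection{Proofs for degenerate and sign-changing couplings}
We now assume $(H1)$, $(H2)$ and $(H4)$. Coercivity may be lost near $\partial K$ and near the zeros of $c_J$ in $D$. The next proposition handles the first region. It also lowers the order from $2J/3$ to $J/2$, which is needed for the second.

\begin{Proposition}\label{layer}
For $|z|\ge2$ we have $\|\Psi(z)\|\le Me^{M|z|^{J/2}}$. Moreover, for each $\eps>0$ there is a compact set $K_\eps\subset D$ such that
\begin{equation}\label{eqlayer}
\|\Psi(z)\|_{L^2(\R^d\setminus K_\eps)}\le M_\eps e^{\eps|z|^{J/2}},\qquad|z|\ge2 .
\end{equation}
\end{Proposition}

\begin{proof}
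Let $x_*\in\partial K$, and let $x_0$ be given by the exterior ball property. The weight $\phi=|x-x_0|^{-2}-|x_*-x_0|^{-2}$ satisfies $\phi\le0$ on $K$ and $\phi(x_*)=0$. It differs from the weight of Lemma \ref{carl}(ii) by a constant.

The functions $\Psi^+(z)$ and $f(z)$ vanish outside $K$. In the term $C(z)\Psi^+$ of \eqref{eqplus} we may therefore replace each $c_j$ by a bounded Lipschitz extension of $c_j|_K$. Let $|z_0|=R$ be large. For $|z-z_0|\le R/2$, the resulting potential $q=C(z)-\lambda$ satisfies $\|q\|_{W^{1,\infty}}\le MR^J$. So Lemma \ref{carl}(ii) applies with $\tau=\tau_0R^{J/2}$, where $\tau_0$ does not depend on $z_0$. For $F(z)=e^{\tau\phi}\Psi^+(z)$ it gives
$$
\|F\|\le MR^{1-3J/4}\|F'\|+MR^{J/4}\qquad\text{for }|z-z_0|\le R/2 .
$$
On this disc $\|F\|\le Me^{MR^{2J/3}}$, by Proposition \ref{order}. Lemma \ref{absorb}, with gain $3J/4>2J/3$, yields
$$
\big\|\exp(\tau_0|z_0|^{J/2}\phi)\,\Psi^+(z_0)\big\|\le M|z_0|^{J/4}\qquad\text{for all large }z_0 .
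$$
The first assertion follows, since $\phi$ is bounded on $K$ and $\Psi^-$ is bounded. On a neighborhood of $x_*$ we have $\tau_0\phi>-\eps/2$, so the norm of $\Psi^+(z)$ on that neighborhood is $O(e^{\eps|z|^{J/2}})$. Cover $\partial K$ by finitely many such open neighborhoods, and let $K_\eps$ be the part of $K$ which they do not cover.
\end{proof}

We next prove two local substitutes for $(A2)$. The first is the resolvent estimate of complex Airy type, and the sign multiplier in its proof is standard in the study of shear flows (see \cite{CZG}). The second is an Agmon estimate.

\begin{Lemma}[Local coercivity]\label{coer}
Let $K'\subset D$ be compact. There are $\eta,\kappa,M>0$ such that the following holds for all $z\in\Sigma_\eta$ and all $v\in H^2(\R^d)$ supported in $K'$.

{\rm(i)} We have $|z|^{2J/3}\|v\|\le M\|P(z)v\|$.

{\rm(ii)} If $K'$ is a closed ball on which $c_J$ has no zero, then
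$$
|z|^J\|e^\varphi v\|\le M\|e^\varphi P(z)v\|
$$
for every real Lipschitz function $\varphi$ with $|\nabla\varphi|\le\kappa|z|^{J/2}$.
\end{Lemma}

\begin{proof}
Write $c=c_J$, $\Lambda=|z|^J$ and $P=P(z)$. The constants $M$ below do not depend on $\eta$ or $\kappa$. By the last line of $(H4)$,
\begin{equation}\label{symbol}
|C(z)\mp i\Lambda c|\le M\eta\Lambda|c|\qquad\text{on }K',\text{ for }z\in\Sigma^\pm_\eta .
\end{equation}

(i) For $s>0$ set $m_s=\max(-1,\min(1,c/s))$, so that $\nabla m_s=s^{-1}1_{\{|c|<s\}}\nabla c$ a.e. in $D$. Since $\nabla c\ne0$ at the zeros of $c$, there are $s_0>0$ and a smooth vector field $b$ such that $b\cdot\nabla c\ge1$ on $K'\cap\{|c|\le s_0\}$. For $s\le s_0$, integration by parts gives
\begin{equation}\label{thin}
\int_{|c|<s}|v|^2\le s\int(b\cdot\nabla m_s)|v|^2\le M_1s\|v\|\|v\|_{H^1}.
\end{equation}
Taking $M_1\ge1/s_0$, the final bound holds for all $s>0$.

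Assume $\|v\|=1$ and set
$$
N=\|v\|_{H^1},\qquad s=\frac1{2M_1N},\qquad Q=\Lambda\int m_sc\,|v|^2 .
$$
By \eqref{thin}, at most half of the mass of $v$ lies in $\{|c|<s\}$. Also $m_sc\ge0$, and $m_sc=|c|$ on $\{|c|\ge s\}$. Hence
\begin{equation}\label{Qlow}
Q\ge\frac{\Lambda s}2=\frac{\Lambda}{4M_1N},\qquad \Lambda\int|c||v|^2\le Q+\frac{\Lambda s}2\le2Q .
\end{equation}
With the multiplier $m_s$, the operator $A$ cancels up to a commutator:
$$
\im\langle Pv,m_sv\rangle=\int m_s\im C(z)\,|v|^2+\im\int\bar v\,\nabla m_s\cdot\nabla v .
$$
By \eqref{symbol}, for small $\eta$ this gives $Q/2\le\|Pv\|+MN^2$. On the other hand, the real part of $\langle Pv,v\rangle$, together with \eqref{hardy}, \eqref{symbol} and \eqref{Qlow}, gives $N^2\le\|Pv\|+MN+M\eta Q$. For small $\eta$ these two inequalities imply $N^2+Q\le M(\|Pv\|+1)$. By \eqref{Qlow},
$$
\Lambda\le4M_1NQ\le M(\|Pv\|+1)^{3/2}.
$$
Since $\Lambda\ge\eta^{-J}$, assertion (i) follows after decreasing $\eta$.

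(ii) Put $w=e^\varphi v$ and $g=e^\varphi Pv$. Then
$$
\langle g,w\rangle=\|\nabla w\|^2-\|w\nabla\varphi\|^2+2i\im\int\bar w\,\nabla\varphi\cdot\nabla w+\int(V-\lambda+C(z))|w|^2 .
$$
For $\kappa\le1$, the real part gives $\|\nabla w\|^2\le M(\|g\|\|w\|+\Lambda\|w\|^2)$. The function $c$ has constant sign on $K'$, so the imaginary part gives
$$
\tfrac12\min_{K'}|c|\ \Lambda\|w\|^2\le\|g\|\|w\|+\kappa\big(\Lambda\|w\|^2+\|\nabla w\|^2\big).
$$
For small $\kappa$ we conclude that $\Lambda\|w\|\le M\|g\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nobound} under $(H4)$]
For $\chi\in C_c^\infty(D)$, equation \eqref{eqPsi} gives
\begin{equation}\label{cut}
P(z)(\chi\Psi)=\omega z\,\partial_z(\chi\Psi)-[\Delta,\chi]\Psi .
\end{equation}

\emph{Step 1: the commutator.} Let $\mathcal O$ be an open neighborhood of $\operatorname{supp}\nabla\chi$ and let $\eps>0$. We claim that, as $|z|\to\infty$,
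\begin{equation}\label{cacc}
\|\Psi\|_{L^2(\mathcal O)}=O\big(e^{\eps|z|^{J/2}}\big)\quad\Longrightarrow\quad\|[\Delta,\chi]\Psi\|=O\big(e^{2\eps|z|^{J/2}}\big).
\end{equation}
Take a real $\zeta\in C_c^\infty(\mathcal O)$ equal to $1$ near $\operatorname{supp}\nabla\chi$. Test \eqref{eqPsi} against $\zeta^2\Psi$, take the real part and use \eqref{hardy}. This gives
$$
\|\zeta\Psi\|_{H^1}^2\le M|z|^J\|\Psi\|^2_{L^2(\mathcal O)}+M|z|\,\|\partial_z\Psi\|_{L^2(\mathcal O)}\|\Psi\|_{L^2(\mathcal O)} .
$$
Cauchy's inequality on discs of radius $1$ bounds $\partial_z\Psi$, and \eqref{cacc} follows.

\emph{Step 2: from the boundary layer to the whole space.} Fix $\eps>0$, and choose $\chi\in C_c^\infty(D)$ equal to $1$ near $K_\eps$. Apply Lemma \ref{coer}(i) to $F=\chi\Psi$. By \eqref{cut}, \eqref{eqlayer} and \eqref{cacc}, there are $\eta$ and $M$, depending on $\eps$, such that
$$
\|F\|\le M|z|^{1-2J/3}\|F'\|+Me^{2\eps|z|^{J/2}}\qquad\text{on }\Sigma_\eta .
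$$
By Proposition \ref{layer}, we can use Lemma \ref{absorb} with gain $2J/3>J/2$. In \eqref{gain} we take $\delta$ so small that $(1+\delta)^{J/2}\le3/2$. We obtain $\|\chi\Psi\|=O(e^{3\eps|z|^{J/2}})$ along $\mathcal R$. By \eqref{eqlayer} the same bound holds for $\Psi$, and hence for $\Psi^+$. Lemma \ref{PL} extends it to the whole plane, with $3\sqrt2\,\eps$ in place of $3\eps$. Since $\eps$ was arbitrary,
\begin{equation}\label{minimal}
\|\Psi(z)\|=O\big(e^{\eps|z|^{J/2}}\big)\qquad\text{as }|z|\to\infty,\text{ for every }\eps>0 .
\end{equation}

\emph{Step 3: termination of the cascade.} The set $G=\{x\in D:c_J(x)\ne0\}$ is open and nonempty. Let $K'=\overline B(x_1,3r)\subset G$. Choose $\chi\in C_c^\infty(B(x_1,3r))$ equal to $1$ on $B(x_1,2r)$. Let $\eta$ and $\kappa$ be given by Lemma \ref{coer}. For $z_0\in\mathcal R$ of large modulus $R$, set
$$
\varphi(x)=\kappa(R/2)^{J/2}\big(r-|x-x_1|\big),\qquad F(z)=e^\varphi\chi\Psi(z).
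$$
We work on a disc $|z-z_0|\le\delta R$ contained in $\Sigma_\eta$, with $\delta\le1/2$ independent of $R$.

On $\operatorname{supp}\nabla\chi$ we have $\varphi\le-\kappa r(R/2)^{J/2}$. By \eqref{minimal} and \eqref{cacc} with $\eps$ small, $\|e^\varphi[\Delta,\chi]\Psi\|$ is therefore bounded on the disc, uniformly in $R$. Lemma \ref{coer}(ii) and \eqref{cut} now give
$$
\|F\|\le MR^{1-J}\|F'\|+M,
$$
while $\|F\|\le Me^{MR^{J/2}}$ on the disc. Lemma \ref{absorb}, with gain $J$, yields $\|F(z_0)\|\le M$.

Since $\varphi\ge0$ on $B(x_1,r)$, the entire function $1_{B(x_1,r)}\Psi^+$ is bounded on $\mathcal R$. It vanishes at $z=0$, so it is zero by Lemma \ref{PL}. As $x_1\in G$ was arbitrary, $u_n=0$ on $G$ for all $n\ge1$.

\emph{Step 4: descent.} By $(H4)$ all the $c_j$ vanish on $D\setminus G$. The exterior ball property shows that no point of $\partial K$ is a density point of $K$, so $\partial K$ has measure zero. Lemma \ref{descent} applies, and all the $u_n$ vanish.
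\end{proof}

\subsection{Proofs for the examples}

\begin{proof}[Proof of Corollary \ref{dipole}]
Let $J$ be the degree of $F$ and let $F_J$ be the coefficient of $e^{-iJ\omega t}$. Translate time so that $F_J>0$, and take $K=\overline D$. In the first case $c_J=F_J\chi$ has no zero in $D$. In the second case $c_J=F_J\chi\,\mathcal E\cdot x$, and $\nabla c_J=F_J\chi\,\mathcal E\ne0$ at its zeros in $D$. So $(H2)$ and $(H4)$ hold. Apply Theorem \ref{ionization}, which is proved in the appendix.
\end{proof}

\begin{proof}[Proof of Proposition \ref{counter}]
We use Madelung's variables. Let $\phi_0>0$ be the radial ground state, with $A\phi_0=E\phi_0$. Let $g\ne0$ be smooth, real, radial and supported in $1\le|x|\le2$. For small $\eps>0$ define the radial functions
$$
\varrho=\phi_0^2+\eps\cos(\omega t)\Delta g>0,\qquad
S(t,r)=-\frac{\eps\omega}2\sin(\omega t)\int_r^\infty\frac{g'(s)}{\varrho(t,s)}\,ds .
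$$
Then $\varrho_t+2\operatorname{div}(\varrho\nabla S)=0$. Consequently $\psi=\sqrt\varrho\,e^{i(S-Et)}$ is a Floquet bound state for the real potential
$$
W=E-V-S_t-|\nabla S|^2+\frac{\Delta\sqrt\varrho}{\sqrt\varrho}.
$$
This potential vanishes for $|x|\ge2$, is analytic in $t$, and is $O(\eps)$.

Suppose that $W$ did not depend on $t$. The Fourier coefficients of $e^{iEt}\psi$ of index $n\ne0$ would be compactly supported solutions of $(A+W-E-n\omega)u=0$, and so they would vanish. Then $\varrho$ would not depend on $t$. This is false, because $\Delta g\not\equiv0$.
\end{proof}

\section{Discussion, generalizations and further questions}\label{sdisc}

Each round of the proof compares the growth of the weighted state with the gain in an estimate for a single equation. Under $(H3)$ there is one comparison, $2J/3<J$. Under $(H4)$ there are three: $2J/3<3J/4$, then $J/2<2J/3$, then $J/2<J$. The amplitude and the frequency affect only the constants. This is why no exceptional values appear.

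The following cases are not settled here.

\begin{itemize}
\item \emph{Cavities and degenerate interior zeros.} At a nondegenerate double zero of $c_J$, scaling suggests a gain of $J/2$, which equals the order of $\Psi$. Our argument stops there. It also stops if the field vanishes in a cavity enclosed by its support. We do not know whether bound states can occur in these cases, as they do for the point potentials of \cite{RCL}.

\item \emph{Other dipole fields.} Without a cutoff the equations do not decouple near infinity, and Proposition \ref{order} is not available. For circular polarization $c_J$ takes values of every argument, and neither $(H3)$ nor $(H4)$ holds.

\item \emph{Rates.} The results of \cite{AB13} are observability inequalities, whereas Theorem \ref{nobound} is a uniqueness theorem. A quantitative version could give lower bounds for ionization rates in strong fields.
\end{itemize}

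\section{Appendix: proof of complete ionization}

We deduce Theorem \ref{ionization} from Theorem \ref{nobound}. The method is standard, and the conjugate operator is that of Yokoyama \cite{Yok}. We give the details because our fields may be discontinuous.

Let $T=2\pi/\omega$. We identify $(u_n)\in\ell^2(\Z;X)$ with the $T$-periodic function $\Phi(t)=\sum u_ne^{-in\omega t}$, and write $p=-i\nabla$. Set
$$
\mathcal F_0=\bigoplus_n(p^2-n\omega),\qquad \mathcal F_1=\bigoplus_n(A-n\omega),\qquad\mathcal F=\mathcal F_1+\mathcal W,
$$
where $(\mathcal Wu)_n=\sum_jc_ju_{n-j}$. The operator $\mathcal F$ is self-adjoint. By Theorem \ref{nobound} it has no eigenvalue. Its group is given by \cite{How,Y77}
\begin{equation}\label{howland}
(e^{-is\mathcal F}\Phi)(t)=U(t,t-s)\Phi(t-s).
\end{equation}

We use Mourre's theorem \cite{Mou}, combined with \cite[Theorem XIII.30]{RS}, in the following form. \emph{Let $\Gamma$ be self-adjoint. Assume that $e^{is\Gamma}$ preserves $D(\mathcal F)$, and that $e^{-is\Gamma}\mathcal Fe^{is\Gamma}-\mathcal F$ is a bounded operator, strongly $C^2$ in $s$, with derivative $i[\mathcal F,\Gamma]$ at $s=0$. Let $I$ be a bounded open interval which contains no eigenvalue, and assume that}
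\begin{equation}\label{mourre}
1_I(\mathcal F)\,i[\mathcal F,\Gamma]\,1_I(\mathcal F)\ge\kappa1_I(\mathcal F)+\text{a compact operator},\qquad\kappa>0 .
\end{equation}
\emph{Then $\int_\R\|\langle\Gamma\rangle^{-1}e^{-is\mathcal F}\Phi\|^2ds<\infty$ whenever $\Phi$ has compact spectral support in $I$.}

\smallskip
\emph{Step 1: the commutators.} Let $g(\xi)=\xi/(1+|\xi|^2)$, and let
$$
\Gamma=\tfrac12\big(x\cdot g(p)+g(p)\cdot x\big)=x\cdot g(p)-\tfrac i2(\operatorname{div}g)(p)
$$
act on each component. The group $e^{is\Gamma}$ is induced by the flow of $g$ in Fourier space. It preserves $H^2$ and the Schwartz class.

We have $i[p^2,\Gamma]=h(p^2)$ with $h(\sigma)=2\sigma/(1+\sigma)$, and the second commutator is bounded too. By the pseudodifferential calculus, $[V_\infty,\Gamma]$ has a symbol of order $\langle x\rangle^{-\mu}\langle\xi\rangle^{-2}$. So it is compact, and its commutator with $\Gamma$ is bounded.

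Let $Y$ be $V_c$ or one of the $c_j$. Then $xY$ is bounded with compact support, $Y\langle p\rangle^{-1}$ is bounded, and $Y\langle p\rangle^{-2}$ is compact. Hence $Y\Gamma$ and $\Gamma Y$ are compact. Inserting a smooth cutoff equal to $1$ on the support of $Y$, we see that $Y\Gamma^2$, $\Gamma Y\Gamma$ and $\Gamma^2Y$ are bounded.

The regularity hypothesis of Mourre's theorem follows, and
$$
i[\mathcal F,\Gamma]=h(p^2)+\mathcal B .
$$
Here $\mathcal B$ belongs to the class $\mathcal C$ of finite sums of operators of the form (shift in $n$)$\,\otimes\,$(compact operator on $X$).

\smallskip
\emph{Step 2: the Mourre estimate.} For nonreal $\zeta$, the operators $(A-n\omega-\zeta)^{-1}$ and $(p^2-n\omega-\zeta)^{-1}$ tend strongly to $0$ as $|n|\to\infty$. So the product, in either order, of an element of $\mathcal C$ with a resolvent of $\mathcal F_0$ or $\mathcal F_1$ is compact. The same is true for $\mathcal F$, because $\mathcal W$ is bounded.

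Let $I$ be an open interval whose closure does not meet $\omega\Z$. Choose $f\in C_c(\R\setminus\omega\Z)$ equal to $1$ on $I$. Choose $\vartheta\in C_c(\R;[0,1])$ equal to $1$ near $0$, with support so small that $\vartheta(p^2)f(\mathcal F_0)=0$. We have
$$
\vartheta(p^2)\big[(\mathcal F-\zeta)^{-1}-(\mathcal F_0-\zeta)^{-1}\big]=-(\mathcal F_0-\zeta)^{-1}\vartheta(p^2)(V+\mathcal W)(\mathcal F-\zeta)^{-1}.
$$
This operator is compact, since $\vartheta(p^2)(V+\mathcal W)\in\mathcal C$. Approximating $f$ uniformly by linear combinations of the functions $(\cdot-\zeta)^{-1}$, we find that $\vartheta(p^2)f(\mathcal F)$ is compact. Since $h\ge\kappa(1-\vartheta)$ on $[0,\infty)$ for some $\kappa>0$, estimate \eqref{mourre} follows.

\smallskip
\emph{Step 3: integrated local decay.} The operator $\Gamma\langle x\rangle^{-1}$ is bounded. The countable set $\omega\Z$ has zero spectral measure, because $\mathcal F$ has no eigenvalue. By Mourre's theorem and \eqref{howland},
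$$
\int_0^T\!\!\int_\R\|\langle x\rangle^{-1}U(t+s,t)\Phi(t)\|^2\,ds\,dt<\infty
$$
for a dense set of $\Phi$. Let $\mathcal M$ be the space of all $\psi_0\in X$ such that $\langle x\rangle^{-1}U(\cdot,0)\psi_0\in L^2(\R;X)$. For the functions $\Phi$ above, $U(0,t)\Phi(t)\in\mathcal M$ for a.e. $t\in(0,T)$. If $\psi_0\perp\mathcal M$, then $U(\cdot,0)\psi_0$ is orthogonal to all these $\Phi$ in $L^2(0,T;X)$, and so $\psi_0=0$. Thus $\mathcal M$ is dense. By unitarity, it suffices to prove \eqref{ion} for $\psi(t)=U(t,0)\psi_0$ with $\psi_0\in\mathcal M$.

\smallskip
\emph{Step 4: the limit.} For $v\in C_c^\infty(\R^d)$, the function $t\mapsto\langle\psi(t),v\rangle$ is Lipschitz and square integrable. Hence $\psi(t)\rightharpoonup0$ as $t\to+\infty$.

Choose $a$ with $A+a\ge0$, and put $Q_N=N(A+a+N)^{-1}$ for $N\ge1$. Then $0\le Q_N\le1$, and $Q_N\to1$ strongly. The commutator $[A,\langle x\rangle]$ is of first order with bounded coefficients. So $\langle x\rangle^{-1}Q_N\langle x\rangle$ is bounded uniformly in $N$. As $Q_N$ commutes with $A$ and $W$ has compact support,
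$$
\Big|\frac d{dt}\langle Q_N\psi,\psi\rangle\Big|\le2|\langle W\psi,Q_N\psi\rangle|\le M\|\langle x\rangle^{-1}\psi(t)\|^2,
$$
with $M$ independent of $N$. The right side is integrable. Given $\eps>0$, we can therefore choose first $t_0$ and then $N$ so that
$$
\|(1-Q_N)\psi(t)\|^2\le\langle(1-Q_N)\psi(t),\psi(t)\rangle\le\eps^2\qquad\text{for all }t\ge t_0 .
$$
The operator $1_{\{|x|<L\}}Q_N$ is compact, so $1_{\{|x|<L\}}Q_N\psi(t)\to0$ in norm. Hence $\limsup_{t\to+\infty}\|1_{\{|x|<L\}}\psi(t)\|\le\eps$. This proves Theorem \ref{ionization}. \qed

\end{document}
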